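\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title{Debye--H\"uckel fluctuations around the thermal equilibrium measure of Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Coulomb gases in dimension $d\geq 3$ whose coupling is below a constant depending only on $d$. This includes the whole intermediate regime $N^{-1}\ll\beta\ll N^{2/d-1}$. We prove that the variance of every bounded linear statistic is given by the Debye--H\"uckel quadratic form, up to a small relative error, with matching Gaussian concentration. No regularity is required of the potential, the droplet or the test function. We deduce a central limit theorem that holds up to and across the boundary of the droplet, also at fixed coupling. The main tool is a pointwise inequality for the rate at which a particle can be inserted, which controls the negative term in a Bochner identity.
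\end{abstract}

\section{Introduction}

\subsection{Coulomb gases and their linear statistics}

Let $d\geq3$ and let $g(x)=c_d|x|^{2-d}$ solve $-\Delta g=\delta_0$ in $\R^d$. The Coulomb gas with $N$ particles, potential $V$ and inverse temperature $\beta>0$ is the probability measure
\begin{equation}
d\PP_{N,\beta}\propto e^{-\beta\mathcal H_N}\,dx_1\cdots dx_N,\qquad
\mathcal H_N=\sum_{i<j}g(x_i-x_j)+N\sum_iV(x_i).
\end{equation}
Both $\beta$ and $V$ may depend on $N$. The equilibrium measure $\mu_V$ minimizes $\frac12\iint g\,d\mu\,d\mu+\int V\,d\mu$ among probability measures. Adding the entropy $\frac1{N\beta}\int\mu\log\mu$ gives the thermal equilibrium measure $\mu_\beta$, which is characterized by
\begin{equation}\label{EL}
\mu_\beta=\mathrm{const}\cdot\exp\big(-N\beta(V+g*\mu_\beta)\big).
\end{equation}

Padilla-Garza \cite{PG} showed that for $\beta\gg1/N$ the empirical measure $\mathrm{emp}_N=\frac1N\sum_i\delta_{x_i}$ is, with high probability, within $O(N^{-1/d})$ of $\mu_\beta$ in the bounded Lipschitz norm, and that no configuration does better. The test function that saturates this bound depends on the configuration. For a fixed function $f$, the linear statistic
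\begin{equation}
\ell(f)=\sum_if(x_i)
\end{equation}
should fluctuate much less, because charge fluctuations are screened. The theory of Debye and H\"uckel \cite{DH} predicts that it is Gaussian, with a variance obtained by linearizing \eqref{EL}. The purpose of this paper is to prove that prediction for all test functions and all confining potentials at once.

\section{Statement of main results}

Let $\rho=N\|\mu_\beta\|_\infty$ be the maximal density, and set
\begin{equation}
\Gamma=\beta\rho^{1-2/d},\qquad \delta=\Gamma+N^{-1}.
\end{equation}
The coupling $\Gamma$ is, up to a constant, $\beta$ times the energy of two particles at distance $\rho^{-1/d}$. We make two hypotheses.
\begin{itemize}
\item[1.] The potential $V:\R^d\to\R\cup\{+\infty\}$ is measurable, and \eqref{EL} has a solution which is a bounded probability density.
\item[2.] $\delta\leq\delta_0$, where $\delta_0>0$ depends only on $d$.
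\end{itemize}
Hard walls are allowed, and every bounded probability density is the thermal equilibrium measure of some $V$. Throughout, $C$ and $c$ are positive constants depending only on $d$, unless they carry a subscript. We identify measures with their densities, and $\dot H^1$ is the completion of $C_c^\infty(\R^d)$ for the norm $\|\nabla\phi\|_2$.

\begin{definition}
The Debye--H\"uckel form of a bounded measurable function $f$ is
\begin{equation}\label{defQ}
\Q(f)=\min_{\phi\in\dot H^1,\ \alpha\in\R}\Big\{N\int(f-\phi-\alpha)^2\,d\mu_\beta+\frac1\beta\int|\nabla\phi|^2\Big\}.
\end{equation}
For the minimizer we write $w_f=f-\phi-\alpha\in L^\infty(\mu_\beta)$ and $I(f)=N\int w_f^2\,d\mu_\beta$.
\end{definition}

We have $I(f)\leq\Q(f)$, and $\|w_f\|_\infty\leq\osc f$ by Lemma \ref{form}. The ratio $I(f)/\Q(f)$ measures the part of the fluctuation carried by scales at or below the Debye length. We always assume that $f$ is not $\mu_\beta$-a.e.\ constant. The main result is the following.

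\begin{theorem}\label{variance}
There is a sequence $\omega_N\to0$, depending only on $d$, such that under hypotheses 1 and 2, for every bounded $f$,
\begin{equation}\label{mainvar}
\Big|\frac{\Var\ell(f)}{\Q(f)}-1\Big|\leq Ce(f),\qquad
e(f):=\sqrt{\frac{\delta I(f)}{\Q(f)}}+\min(\delta,\omega_N)\leq2\sqrt\delta .
\end{equation}
Moreover, the one-point density of the gas lies between $e^{-C\delta}N\mu_\beta$ and $e^{C\delta}N\mu_\beta$ on all of $\R^d$, and
\begin{equation}\label{bias}
\Big|\E\ell(f)-N\int f\,d\mu_\beta\Big|\leq C\delta N\int|w_f|\,d\mu_\beta .
\end{equation}
\end{theorem}

The same form governs the exponential moments.

\begin{theorem}\label{concentration}
Assume hypotheses 1 and 2. If $\|w_f\|_\infty\leq\delta_0$, then
\begin{equation}\label{laplace}
\Big|\log\E\, e^{\ell(f)-\E\ell(f)}-\tfrac12\Q(f)\Big|\leq C\big(e(f)+\|w_f\|_\infty^{1/2}\big)\Q(f).
\end{equation}
For every bounded $f$ and every $t>0$,
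\begin{equation}\label{tail}
\PP_{N,\beta}\big(|\ell(f)-\E\ell(f)|\geq t\big)\leq2\exp\Big(-c\min\Big\{\frac{t^2}{\Q(f)},\frac t{\|w_f\|_\infty}\Big\}\Big).
\end{equation}
Finally, let $N\to\infty$ with $f=f_N$ and $\|w_f\|_\infty^2=o(\Q(f))$. If either $\Gamma\to0$ or $I(f)=o(\Q(f))$, then $(\ell(f)-\E\ell(f))/\sqrt{\Q(f)}$ converges in law to a standard Gaussian.
\end{theorem}

To identify the limiting variance of a fixed test function, we need hypotheses on a fixed potential $V$.
\begin{itemize}
\item[a.] $V$ is $C^2$, tends to $+\infty$ at infinity, and $\int e^{-\theta_0V}<\infty$ for some $\theta_0>0$.
\item[b.] The support $\Sigma$ of $\mu_V$ is the closure of a bounded Lipschitz open set, possibly disconnected. The density of $\mu_V$ is bounded, and positive a.e.\ on $\Sigma$.
\item[c.] The function $\zeta=g*\mu_V+V-c_V$, with $c_V$ chosen so that $\zeta=0$ on $\Sigma$, is positive outside $\Sigma$.
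\end{itemize}

\begin{theorem}\label{global}
Assume a, b and c. Let $N\beta\to\infty$ with $\beta(N\|\mu_V\|_\infty)^{1-2/d}\leq\delta_0/2$. For every bounded Lipschitz function $f$, the variable $\sqrt\beta\,(\ell(f)-\E\ell(f))$ converges in law to a centered Gaussian with variance
\begin{equation}
\sigma^2(f)=\min\Big\{\int|\nabla\phi|^2:\ \phi\in\dot H^1,\ \phi-f\text{ is a.e.\ equal to one constant on }\Sigma\Big\}.
\end{equation}
\end{theorem}

The proofs also give a Poincar\'e inequality whose constant is close to that of independent particles.

\begin{theorem}\label{poincare}
Under hypotheses 1 and 2, every symmetric $F\in L^2(\PP_{N,\beta})$ satisfies
\begin{equation}
\Var F\leq(1+C\sqrt\Gamma)\sum_i\E\Var\big(F\mid(x_j)_{j\neq i}\big).
\end{equation}
\end{theorem}

\section{Applications and motivation}

Macroscopically, a plasma is expected to behave as a conductor occupying $\Sigma$, with a Gaussian free field as its fluctuating potential and a fluctuating charge on its surface \cite{Ja}. Theorem \ref{global} is the precise form of this statement. The minimizer in $\sigma^2(f)$ is harmonic outside $\Sigma$, and its exterior energy is the contribution of the surface. We list four consequences of the results.

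\begin{itemize}
\item Taking $\phi=f\in\dot H^1$ in \eqref{defQ}, the standard deviation of $\int f\,d\,\mathrm{emp}_N$ is at most $C\|\nabla f\|_2/(N\sqrt\beta)$. At fixed coupling and bounded $\mu_\beta$ this is $O(N^{-1/2-1/d})$. The bound \eqref{bias} can be larger, which is why we center at the mean.

\item Suppose that $f$ equals $1$ on one component of $\Sigma$ and $0$ on the others. The charge of that component is then asymptotically Gaussian, with variance $\beta^{-1}$ times the mutual capacitance.

\item Let $A$ be any bounded set of finite perimeter and let $\lambda=(\beta\rho)^{-1/2}$. Mollifying $\mathbf 1_A$ at scale $\lambda$ gives a function $\phi$ with $\|\mathbf 1_A-\phi\|_2^2\leq C\lambda\,\mathrm{Per}(A)$ and $\|\nabla\phi\|_2^2\leq C\lambda^{-1}\mathrm{Per}(A)$. Hence $\Var\ell(\mathbf 1_A)\leq C\rho\lambda\,\mathrm{Per}(A)$. This is the surface law of \cite{MY}, wherever $A$ lies relative to the droplet.

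\item Moving one particle changes $\|\mathrm{emp}_N-\mu_\beta\|_{BL}$ by at most $2/N$. By Theorem \ref{poincare}, this distance, which has order $N^{-1/d}$ in the setting of \cite{PG}, fluctuates by only $O(N^{-1/2})$.
\end{itemize}

\section{Comparison with the literature and range of temperatures}

When $\|\mu_\beta\|_\infty$ is of order one, hypothesis 2 says that $N$ is large and $\beta$ is at most a small constant times $N^{2/d-1}$. This contains the mean-field regime $\beta\sim1/N$, the intermediate regime, and the high-temperature part of the usual scaling $\beta\sim N^{2/d-1}$. We prove nothing at large coupling, where phase transitions are expected. There the concentration inequalities of \cite{CHM,PG} and the local laws of \cite{AS1} still apply, but Gaussian fluctuations remain open for $d\geq3$.

For $d=2$, the central limit theorem is known at every temperature \cite{LS,BBNY,Se}. Boursier and Lebl\'e \cite{BL} recently established a fluid phase at high temperature, using a Helffer--Sj\"ostrand representation. For $d\geq3$, Serfaty \cite{Se} bounded the fluctuations of smooth statistics in the bulk and obtained a conditional central limit theorem. Bounds on the number variance are discussed in \cite{LR}, spectral gaps in the mean-field regime in \cite{BM}, and the harmonic extension formula for the variance in \cite{BLS}. Debye screening for homogeneous grand canonical systems was proved by cluster expansions in \cite{BF,Im}, and the Debye--H\"uckel limit of charge symmetric systems in \cite{Ke}. The results here are unconditional and canonical, and they treat bulk and boundary alike.

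Several ideas in the proof are borrowed.
\begin{itemize}
\item Bochner identities for jump dynamics are due to Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. Our version, which conditions on all but two particles, is close to Garland's method \cite{Ga}.
\item Kondratiev, Kuna and Ohlerich \cite{KKO} observed that such an identity gives a spectral gap when $1-e^{-v}$ is positive definite, $v$ being the pair potential.
\item The passage to variance bounds is the duality argument behind the Brascamp--Lieb inequality \cite{BrL}. The lower bound is of Cram\'er--Rao type, in the spirit of \cite{Me}.
\item Upper bounds on the density through averaging and superharmonicity appear in Thoma's work \cite{Th}.
\end{itemize}
For the Coulomb potential in $d\geq3$, the kernel $1-e^{-v}$ is not positive definite. Its negative part is small, but it is multiplied by an insertion rate which is very large in rare configurations. Proposition \ref{key} is the new ingredient that deals with this.

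\section{Preliminaries}

\subsection{Rescaling and insertion of particles}

We work with a slightly larger family of gases. Let $0\leq\nu\leq2$ with $\int\nu=N$, let $v=\Gamma g$, and let $\varphi$ be a bounded measurable function. Let $\PP_n$ be the law of $n$ particles with density
\begin{equation}\label{family}
\frac1{n!\,K_n}\exp\Big(-\sum_{i<j}v(x_i-x_j)+\sum_i(v*\nu+\varphi)(x_i)\Big)\prod_i\nu(x_i),
\end{equation}
where $K_n$ normalizes. We write $\E_n$ and $\Var_n$ for its expectation and variance, and $\rho_n$ for its one-point density. By \eqref{EL}, dilation by $\rho^{1/d}$ turns $\PP_{N,\beta}$ into $\PP_N$ with $\varphi=0$ and $\nu\leq1$. Until Section \ref{end} we set
\[
\delta=\Gamma+N^{-1}+\|\varphi\|_\infty,\qquad \varepsilon=N^{-1}+\Gamma N^{2/d-1}\leq\delta,
\]
and assume that $\delta$ is small enough. The threshold is lowered finitely many times. Since $\nu\leq2$,
\begin{equation}\label{pot}
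1+\|v*\nu\|_\infty\leq1+C\Gamma N^{2/d}\leq C\varepsilon N .
\end{equation}

For a configuration $Y$, define its potential, its insertion rate and its total insertion rate by
\[
h_Y=\sum_{y\in Y}v(\cdot-y)-v*\nu,\qquad r_Y=\nu e^{\varphi-h_Y},\qquad R_Y=\int r_Y .
\]
We write $Y+x$ for $Y$ with the point $x$ added, and $X^i$ for $X$ with $x_i$ removed. Then $r_{Y+y}(x)=r_Y(x)e^{-v(x-y)}$, and \eqref{family} gives the insertion formula
\begin{equation}\label{GNZ}
K_n\,\E_n\sum_iF(x_i,X^i)=K_{n-1}\,\E_{n-1}\int F(x,Y)\,r_Y(x)\,dx .
\end{equation}

For $L\geq1$, let $v(L)$ be the value of $v$ at radius $L$, and let $v_L=\min(v,v(L))$. This is the convolution of $v$ with the uniform probability on the sphere of radius $L$. We have $\int(v-v_L)=C\Gamma L^2$. Define $h_Y^L$ like $h_Y$, with $v_L$ in place of $v$. Then
\begin{equation}\label{smear}
h_Y\geq h_Y^1-C\Gamma .
\end{equation}

\subsection{On the Debye--H\"uckel form}

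Let $\|m\|_v^2=\iint v(x-y)m(x)m(y)$ and $\D(\phi)=\Gamma^{-1}\int|\nabla\phi|^2$. These are dual norms, with $\D(v*m)=\|m\|_v^2$, and $\D(v_L)=v(L)$. After dilation, \eqref{defQ} becomes
\[
\Q(f)=\min_{\phi,\alpha}\Big\{\int\nu(f-\phi-\alpha)^2+\D(\phi)\Big\}.
\]
We call $m$ \emph{admissible} if $\int m=0$ and $|m|$ is bounded by a multiple of $\nu$.

\begin{lemma}\label{maxp}
Let $m\in L^1\cap L^\infty$ with $\int m=0$ and $m\neq0$, and let $t\in\R$. If $m\leq0$ a.e.\ on $\{v*m>t\}$, then $v*m\leq t$ everywhere.
\end{lemma}

\begin{proof}
Let $H=v*m$. The function $(H-t)_+$ differs from an element of $\dot H^1$ by a constant. Since $\int m=0$, we get $\D((H-t)_+)=\int(H-t)_+m\leq0$. So $(H-t)_+$ is constant, and the constant is zero because $H$ is not constant.
\end{proof}

\begin{lemma}\label{form}
The operator $Tw=w+v*(\nu w)$ is invertible on bounded measurable functions. Every bounded $f$ can be written $f=Tw+\alpha$ with $\int\nu w=0$. Then $w=w_f$, $\|w\|_{L^\infty(\nu)}\leq\osc f$, and with $m_f=\nu w$,
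\begin{equation}\label{dual}
\Q(f)=\int fm_f=I(f)+\|m_f\|_v^2=\max_{m\text{ admissible}}\Big\{2\int fm-\int\frac{m^2}\nu-\|m\|_v^2\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
The map $w\mapsto v*(\nu w)$ is compact, since it sends the unit ball to an equicontinuous family that tends to zero uniformly at infinity. Also $\int\nu w\,Tw\geq\int\nu w^2$, so $T$ is injective, hence invertible. The same inequality gives $\int\nu\,T^{-1}1>0$, so $\alpha$ can be chosen to make $\int\nu w=0$.

By the Cauchy--Schwarz inequality, every value of the expression minimized in $\Q(f)$ is at least every value of the expression maximized in \eqref{dual}. The two agree for $\phi=v*m_f$ and $m=m_f$. This proves \eqref{dual}. If $m_f\neq0$, Lemma \ref{maxp} applied to $\pm m_f$ gives $\inf f\leq v*m_f+\alpha\leq\sup f$, and so $|w|\leq\osc f$.
\end{proof}

We need to compare $v$ with the two kernels
\[
W=1-e^{-v},\qquad \widetilde W=e^{2v_1-v}-1 .
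\]
Our convention for the Fourier transform is such that $\hat v=\Gamma/|k|^2$. The next lemma is proved in Appendix 1.

\begin{lemma}\label{fourier}
There is a constant $C_0$, depending only on $d$, such that with $\gamma(k)=\min(\sqrt\Gamma,C_0|k|)$,
\[
\widehat W\geq\frac{\hat v}{1+\gamma}-C\sqrt\Gamma,\qquad \widehat{\widetilde W}\leq(1+\gamma)\hat v+C\sqrt\Gamma .
\]
\end{lemma}

Accordingly we set
\[
\|m\|_\pm^2=\int(1+\gamma)^{\pm1}\hat v\,|\hat m|^2\frac{dk}{(2\pi)^d},\qquad
\D_+(\phi)=\int\frac{1+\gamma}{\hat v}\,|\hat\phi|^2\frac{dk}{(2\pi)^d}\leq2\D(\phi).
\]
Then $|\int\phi m|\leq\D_+(\phi)^{1/2}\|m\|_-$. Since $\gamma\hat v\leq C_0\sqrt{\Gamma\hat v}$, we also have
\begin{equation}\label{plus}
\D_+(v*m)=\|m\|_+^2\leq\|m\|_v^2+C\sqrt\Gamma\,\|m\|_v\|m\|_2 .
\end{equation}

\subsection{On the insertion rate}

We first construct the cloud that screens a unit charge placed at $x$.

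\begin{lemma}\label{cloud}
For each $x\in\R^d$ there are a function $p_x$ and a number $\alpha_x$ such that
\begin{equation}\label{cloudeq}
p_x+v*(\nu p_x)=v_1(x-\cdot)+\alpha_x,\qquad \int\nu p_x=1,\qquad 0\leq p_x,\ \alpha_x\leq C\delta .
\end{equation}
They depend continuously on $x$.
\end{lemma}

\begin{proof}
Let $\psi$ be either $1$ or $v_1(x-\cdot)$, and let $q=T^{-1}\psi$. The function $q$ is continuous and has a nonnegative limit at infinity. On $\{q<0\}$ it satisfies $-\Delta q=-\Delta\psi-\Gamma\nu q\geq0$. By the minimum principle this set is empty. Hence $0\leq q\leq\psi$.

Call the two solutions $q_0$ and $q_1$. Integrating $Tq_0=1$ against $\nu$ and using \eqref{pot} gives $\int\nu q_0\geq1/(C\varepsilon)$. Averaging $v*(\nu q_1)\leq v_1(x-\cdot)$ over large spheres gives $\int\nu q_1\leq1$. Now take $\alpha_x=(1-\int\nu q_1)/\int\nu q_0$ and $p_x=q_1+\alpha_xq_0$.
\end{proof}

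Let $P_x(Y)=\sum_{y\in Y}p_x(y)$. The next proposition says that if it is easy to insert a particle at $x$, then it is also easy to insert one in the cloud of $x$. It is a deterministic statement.

\begin{proposition}\label{key}
For every $x$ and every configuration $Y$ with at most $N$ points,
\begin{equation}\label{keyeq}
r_Y(x)\leq e^{C\delta}\,\nu(x)\,e^{1-P_x(Y)}\int p_x(y)\,r_Y(y)\,e^{-v(x-y)}\,dy .
\end{equation}
\end{proposition}

\begin{proof}
Integrate the first identity in \eqref{cloudeq} against $\sum_{y\in Y}\delta_y-\nu$, whose mass is nonpositive. This gives
\[
-h_Y^1(x)\leq1-P_x(Y)-\int\nu p_x\,h_Y .
\]
Evaluating the same identity at $x$ gives $\int\nu p_x\,v(x-\cdot)\leq C\delta$. With \eqref{smear}, we obtain
\[
\varphi(x)-h_Y(x)\leq C\delta+1-P_x(Y)+\int\nu p_x\big(\varphi-h_Y-v(x-\cdot)\big).
\]
Exponentiate, and apply Jensen's inequality to the probability measure $\nu p_x$.
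\end{proof}

We will use \eqref{keyeq} together with the following bound, which comes from $te^{1-t}\leq1$ and $p_x\leq C\delta$:
\begin{equation}\label{ladder}
\sum_ip_x(x_i)\,e^{1-P_x(X^i)}\leq e^{C\delta}\qquad\text{for every configuration }X .
\end{equation}
For example, \eqref{GNZ} gives $\rho_n(x)=\frac{K_{n-1}}{K_n}\E_{n-1}r_Y(x)$. Insert \eqref{keyeq}, discard the factor $e^{-v}$, and use \eqref{GNZ} and \eqref{ladder}. The result is
\begin{equation}\label{densup}
\rho_n\leq e^{C\delta}\nu\qquad(n\leq N).
\end{equation}

\subsection{On the thermal equilibrium measure}

The following lemma is needed only for Theorem \ref{global}. It is stated in the original variables and proved in Appendix 2. Sharper estimates under stronger hypotheses are in \cite{AS2}.

\begin{lemma}\label{thermal}
Assume a, b and c, and let $\theta=N\beta\to\infty$. Then $\mu_\beta\leq\|\mu_V\|_\infty e^{-\theta\zeta}$ and $\mu_\beta\to\mu_V$ in $\dot H^{-1}$. Moreover, $\theta\mu_\beta(\R^d\setminus U)\to0$ for every neighborhood $U$ of $\Sigma$.
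\end{lemma}

\section{Proofs}

We begin with a Bochner identity for the dynamics that resamples one particle at a time. Proposition \ref{key} turns it into a coercivity estimate, which gives the Poincar\'e inequality and the upper bound on the variance. The upper bound shows that the electric potential is concentrated, and this determines the one-point density. The lower bound then comes from an explicit test variable.

\subsection{The Bochner identity}

Fix $n$ with $N-3\leq n\leq N$. In this subsection and the next, $X$, $Y$ and $Z$ denote configurations of $n$, $n-1$ and $n-2$ points. We abbreviate
\[
\langle\cdot\rangle_j=\frac{K_{n-j}}{K_n}\E_{n-j},\qquad \kappa_Z(x,y)=r_Z(x)r_Z(y)e^{-v(x-y)} .
\]
The operator $\LL G=\sum_i(G-\E_n[G\mid X^i])$ is bounded, self-adjoint and nonnegative on symmetric functions in $L^2(\PP_n)$. Its kernel consists of the constants, because $\PP_n$ is equivalent to a product measure.

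Let $G$ be bounded and symmetric. Define
\[
G_Y=\frac1{R_Y}\int G(Y+x)\,r_Y(x)\,dx,\qquad u(x;Y)=G(Y+x)-G_Y .
\]
Then $\LL G=\sum_iu(x_i;X^i)$ and $\int r_Yu(\cdot;Y)=0$. Let $a_Z(x)=G_{Z+x}-b_Z$, where the number $b_Z$ is chosen so that $\int r_Za_Z=0$. Let
\[
s_Z(x,y)=G(Z+x+y)-b_Z-a_Z(x)-a_Z(y).
\]
This function is symmetric, and
\begin{equation}\label{split}
u(x;Z+y)=a_Z(x)+s_Z(x,y),\qquad \int\kappa_Z(x,y)\big(a_Z(x)+s_Z(x,y)\big)\,dx=0 .
\end{equation}
Finally, set
\[
\mathsf U=\Big\langle\int r_Yu^2\Big\rangle_1=\E_n[G\LL G],\qquad
\mathsf S=\Big\langle\iint\kappa_Zs_Z^2\Big\rangle_2,\qquad
\mathsf M=\big\langle\|r_Za_Z\|_-^2\big\rangle_2 .
\]

\begin{proposition}\label{bochner}
We have $\E_n(\LL G)^2\geq(1-C\sqrt\Gamma)\,\mathsf U+\mathsf M$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Expanding the square and using \eqref{GNZ} twice,
\[
\E_n(\LL G)^2=\mathsf U+\Big\langle\iint\kappa\,(a(x)+s)(a(y)+s)\Big\rangle_2 ,
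\]
where we omit the index $Z$. By \eqref{split} and symmetry,
\[
\iint\kappa\,(a(x)+s)\,a(y)=0,\qquad \iint\kappa\,a(x)\,s=-\iint\kappa\,a(x)a(y).
\]
Since $\kappa=r(x)r(y)(1-W(x-y))$ and $\int ra=0$, we arrive at the identity
\begin{equation}\label{identity}
\E_n(\LL G)^2=\mathsf U+\mathsf S+\Big\langle\iint W(x-y)\,(ra)(x)\,(ra)(y)\Big\rangle_2 .
\end{equation}
By Lemma \ref{fourier}, the last term is at least $\mathsf M-C\sqrt\Gamma\,\langle\|ra\|_2^2\rangle_2$. It remains to prove that
\begin{equation}\label{hardy}
\big\langle\|ra\|_2^2\big\rangle_2\leq C(\mathsf U+\mathsf S).
\end{equation}

\emph{Step 2.} Apply \eqref{keyeq} to one of the two factors $r_Z(x)$, and use $a^2\leq2u^2+2s^2$:
\[
r_Z(x)^2a_Z(x)^2\leq C\nu(x)\int\kappa_Z(x,y)\,p_x(y)\,e^{1-P_x(Z)}\big(u(x;Z+y)^2+s_Z(x,y)^2\big)\,dy .
\]
The term containing $s^2$ contributes at most $C\mathsf S$, since $p_x$ and $\nu$ are bounded. For the other term, write $\kappa_Z(x,y)=r_Z(y)r_{Z+y}(x)$ and apply \eqref{GNZ} in the variable $y$. Its contribution becomes
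\[
C\Big\langle\int\nu(x)\,r_Y(x)\,u(x;Y)^2\sum_ip_x(y_i)\,e^{1-P_x(Y^i)}\,dx\Big\rangle_1 .
\]
By \eqref{ladder}, this is at most $C\mathsf U$.
\end{proof}

Step 2 can be repeated at a fixed point $x$, with $a=u=1$ and $s=0$. Together with \eqref{densup}, it gives
\begin{equation}\label{second}
\langle r_Z(x)^2\rangle_2\leq C\nu(x)\rho_n(x)\leq C\nu(x)^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{poincare}]
Proposition \ref{bochner} gives $\LL^2\geq(1-C\sqrt\Gamma)\LL$. So the nonzero spectrum of $\LL$ lies above $1-C\sqrt\Gamma$, which is the claim. The same holds for every $\PP_n$ with $N-3\leq n\leq N$.
\end{proof}

\subsection{The upper bound on the variance}

\begin{proposition}\label{upper}
Let $N-3\leq n\leq N$. For every bounded $f$, every $\phi\in\dot H^1$ and every $\alpha\in\R$,
\[
\Var_n\ell(f)\leq(1+C\sqrt\delta)\int\nu(f-\phi-\alpha)^2+(1+C\varepsilon)\,\D_+(\phi).
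\]
\end{proposition}

\begin{proof}
Let $G$ be as above. Since $u$ is centered, $\E_n[\ell(w)\LL G]=\langle\int r_Yuw\rangle_1$ for every $w\in L^2(\nu)$. By \eqref{densup},
\begin{equation}\label{pair1}
\big|\E_n[\ell(w)\LL G]\big|\leq e^{C\delta}\,\mathsf U^{1/2}\Big(\int\nu w^2\Big)^{1/2}.
\end{equation}

Now let $\phi\in C_c^\infty$. We single out one of the $n-1$ points of $Y$ by means of \eqref{GNZ}, and then use \eqref{split}:
\begin{align*}
(n-1)\,\E_n[\ell(\phi)\LL G]
&=\Big\langle\iint\kappa\,(a(x)+s)\,\phi(x)\Big\rangle_2\\
&=\Big\langle\iint\kappa\,a(x)\big(\phi(x)-\phi(y)\big)\Big\rangle_2
=\Big\langle\int ra\,(R_Z\phi+\psi_Z)\Big\rangle_2,
\end{align*}
where $\psi_Z=W*(r_Z\phi)-\phi\,(W*r_Z)$. The absolute value of the right side is at most
\[
\mathsf M^{1/2}\Big(\langle R_Z^2\rangle_2^{1/2}\,\D_+(\phi)^{1/2}+\langle\D_+(\psi_Z)\rangle_2^{1/2}\Big).
\]
Since $\langle\iint\kappa\rangle_2=n(n-1)$ and $W\leq v$, the bounds \eqref{second} and \eqref{pot} give
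\[
\langle R_Z^2\rangle_2\leq n(n-1)+C\varepsilon N^2 .
\]
Next, $|\nabla W|\leq|\nabla v|$. Minkowski's inequality and \eqref{second} give, pointwise,
\[
\langle|\nabla\psi_Z|^2\rangle_2^{1/2}\leq C\big(|\nabla v|*(\nu|\phi|)+|\phi|\,(|\nabla v|*\nu)+|\nabla\phi|\,(v*\nu)\big).
\]
By the Hardy--Littlewood--Sobolev and H\"older inequalities, the first two terms have $L^2$ norm at most $C\Gamma\|\nu\|_{d/2}\|\phi\|_{2d/(d-2)}$. We have $\|\nu\|_{d/2}\leq CN^{2/d}$. Sobolev's inequality and \eqref{pot} therefore yield
\[
\langle\D_+(\psi_Z)\rangle_2^{1/2}\leq C\varepsilon N\,\D(\phi)^{1/2}.
\]
Altogether,
\begin{equation}\label{pair2}
\big|\E_n[\ell(\phi)\LL G]\big|\leq(1+C\varepsilon)\,\mathsf M^{1/2}\,\D_+(\phi)^{1/2},
\end{equation}
and this extends to $\phi\in\dot H^1$ by density.

Add \eqref{pair1}, with $w=f-\phi-\alpha$, to \eqref{pair2}. By the Cauchy--Schwarz inequality and Proposition \ref{bochner}, $\E_n[\ell(f)\LL G]^2$ is at most $\E_n(\LL G)^2$ times the right side of the proposition. The functions $\LL G$ are dense among symmetric functions of mean zero, so the proof is complete.
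\end{proof}

\subsection{The potential and the one-point density}

Let $\bar h_n=\E_nh_X=v*(\rho_n-\nu)$.

\begin{proposition}\label{density}
For $N-3\leq n\leq N$, $L\geq1$, $|t|\leq4$ and $x\in\R^d$,
\begin{equation}\label{subg}
1\leq\E_n\exp\big(t(h^L(x)-\E_nh^L(x))\big)\leq e^{Cv(L)} .
\end{equation}
For $N-2\leq n\leq N$,
\begin{equation}\label{dens}
\rho_n=e^{O(\delta)}\nu,\qquad \|\bar h_n\|_\infty\leq C\delta,\qquad K_n/K_{n+1}=e^{O(\delta)} .
\end{equation}
\end{proposition}

\begin{proof}
Tilting $\PP_n$ by $e^{th^L(x)}$ adds $tv_L(x-\cdot)$ to $\varphi$, and this function is bounded by $C\Gamma$. By Proposition \ref{upper}, the variance of $h^L(x)$ under the tilted measure is at most $C\D(v_L)=Cv(L)$. Integrating twice in $t$ gives \eqref{subg}.

By \eqref{densup}, $\E_nh^1=\bar h_n+O(\Gamma)$. We now use Jensen's inequality for the lower bounds, and \eqref{smear} and \eqref{subg} for the upper bounds. For $N-3\leq n\leq N$ they give
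\begin{equation}\label{factor}
\E_nr(x)=\nu(x)e^{-\bar h_n(x)+O(\delta)},\qquad \E_n[r(x)r(y)]=e^{O(\delta)}\,\E_nr(x)\,\E_nr(y).
\end{equation}
Let $n\geq N-2$. By \eqref{GNZ} and \eqref{factor},
\begin{align*}
\rho_{n+1}(x)&=\frac{K_{n-1}}{nK_{n+1}}\int\E_{n-1}[r(x)r(y)]\,e^{-v(x-y)}\,dy\\
&=e^{O(\delta)}\frac{K_n^2}{K_{n-1}K_{n+1}}\,\rho_n(x)\Big(1-\frac{W*\rho_n(x)}n\Big).
\end{align*}
The last factor is $1-O(\delta)$, by \eqref{pot}. Comparing total masses shows that $\rho_{n+1}=e^{O(\delta)}\rho_n$. With $c_n=\log(K_n/K_{n+1})$, the first part of \eqref{factor} then gives
\[
\rho_n=\nu\,e^{c_n-\bar h_n+O(\delta)} .
\]

Put $m=\rho_n-\frac nN\nu$. Then $\int m=0$ and $v*m=\bar h_n+O(\delta)$, so
\[
m=\tfrac nN\,\nu\,\big(e^{c_n-v*m+O(\delta)}-1\big).
\]
Lemma \ref{maxp}, applied to $\pm m$, gives $|v*m-c_n|\leq C\delta$ everywhere. If $m=0$, this is immediate from the last display. Since $v*m$ vanishes at infinity, $|c_n|\leq C\delta$, and \eqref{dens} follows.
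\end{proof}

\subsection{The lower bound on the variance}

We would like to test $\ell(f)$ against $\sum_im(x_i)/r_{X^i}(x_i)$. This variable is not square integrable, because of close pairs. We therefore introduce the cutoff
\[
\chi_L(x;Y)=\exp\Big(-\sum_{y\in Y}(v-v_L)(x-y)\Big)\in[0,1].
\]

\begin{lemma}\label{cutoff}
Let $b\in L^1\cap L^2$, possibly complex valued, and let $F(Y)=\int b\,\chi_L(\cdot;Y)$. For $n=N-1$ and $n=N-2$,
\begin{equation}\label{cut}
\E_n|F-\E_{N-1}F|^2\leq C\Gamma^2L^4\|b\|_2^2 .
\end{equation}
Moreover, the ratio $\eta=K_{N-2}K_N/K_{N-1}^2$ satisfies $\eta\leq1+C\min(\delta,\omega_N)$, where $\omega_N\to0$ depends only on $d$.
\end{lemma}

\begin{proof}
We have $|F(Y+y)-F(Y)|\leq|b|*(v-v_L)(y)$. Let $B=\Gamma L^2\|b\|_2$. By \eqref{densup} and Young's inequality,
\[
\E_n\sum_i|F(X)-F(X^i)|^2\leq CB^2 .
\]
The Poincar\'e inequality then gives $\Var_nF\leq CB^2$. To compare the two means, \eqref{GNZ} gives
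\begin{multline*}
\E_{N-1}F-\E_{N-2}F=\frac1{N-1}\E_{N-1}\sum_i\big(F(X)-F(X^i)\big)\\
+\frac{K_{N-2}}{(N-1)K_{N-1}}\Cov_{N-2}(R,F).
\end{multline*}
By \eqref{smear}, \eqref{subg} and \eqref{dens}, we have $\|r(x)\|_{L^4(\PP_{N-2})}\leq C\nu(x)$, so $\E_{N-2}R^2\leq CN^2$. Both terms above are therefore $O(B)$, which proves \eqref{cut}.

The bound $\eta\leq1+C\delta$ follows from \eqref{dens}. For the other bound we work under $\PP_{N-2}$. By \eqref{GNZ}, $\eta\leq\E R^2/(\E R)^2$, and $\E R\geq cN$ by \eqref{dens}. Let $\xi=h^L-\E h^L$. Then
\[
re^{\xi}=b\,\chi_L,\qquad b=\nu\exp\big(\varphi+(v-v_L)*\nu-\E h^L\big)\leq C_L\nu .
\]
So $\Var\int re^\xi\leq C_LN$ by \eqref{cut}. Expanding the fourth power and using \eqref{subg} gives $\E(1-e^{\xi(x)})^4\leq Cv(L)$. Hence $R-\int re^\xi$ has $L^2$ norm at most $CNv(L)^{1/4}$. We conclude that
\[
\eta-1\leq C_L/N+CL^{(2-d)/2},
\]
where $C_L$ depends only on $L$ and $d$. Take $\omega_N$ to be the infimum of the right side over $L\geq1$.
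\end{proof}

\begin{proposition}\label{lower}
Let $f$ be bounded, let $m$ be admissible, and let $J=\int m^2/\nu$. Then
\[
\int fm\leq C\Gamma\sqrt{\Q(f)J}+\sqrt{\Var_N\ell(f)}\,\Big[(1+C\sqrt\delta)J+\eta\big(\|m\|_++C\sqrt{\Gamma J}\big)^2\Big]^{1/2}.
\]
\end{proposition}

\begin{proof}
By \eqref{densup}, $\E_{N-1}\chi_1(x;Y)\geq1-C\Gamma$. Let $b=m/\E_{N-1}\chi_1$ and $m_Y=b\,\chi_1(\cdot;Y)$. Then $\E_{N-1}m_Y=m$ and $\|b\|_2^2\leq CJ$. Define
\[
\tilde u(x;Y)=\frac{m_Y(x)}{r_Y(x)}=\frac{b(x)}{\nu(x)}\exp\big(h^1_Y-\varphi-(v-v_1)*\nu\big)(x),\qquad
\Theta=\sum_i\tilde u(x_i;X^i).
\]
The variable $\Theta$ is bounded, and $\tilde u(x;Z+y)=\tilde u(x;Z)e^{v_1(x-y)}$. Write $z_j=K_{N-j}/K_N$, so that $\eta=z_2/z_1^2$.

By \eqref{GNZ}, $\E_N\Theta=z_1\int m=0$ and
\[
\E_N[\ell(f)\Theta]=z_1\Big(\int fm+\Cov_{N-1}\Big(\ell(f),\int m_Y\Big)\Big).
\]
The covariance is $O(\Gamma\sqrt{\Q(f)J})$, by Proposition \ref{upper} and \eqref{cut}. Again by \eqref{GNZ},
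\[
\E_N\Theta^2=z_1\E_{N-1}\int m_Y\tilde u+z_2\,\E_{N-2}\iint m_Z(x)m_Z(y)\big(1+\widetilde W(x-y)\big).
\]
Proposition \ref{density} gives $\E_{N-1}e^{h^1(x)}\leq e^{C\delta}$ and $z_1=e^{O(\delta)}$. So the first term is at most $z_1^2(1+C\delta)J$. By \eqref{cut} and Lemma \ref{fourier}, the second is at most
\[
z_2\big(\E_{N-2}\|m_Z\|_+^2+C\sqrt\Gamma J\big).
\]

It remains to compare $m_Z$ with $m$. For $|k|\leq1$, apply \eqref{cut} to $b(x)e^{-ik\cdot x}$, which gives $\E_{N-2}|\hat m_Z(k)-\hat m(k)|^2\leq C\Gamma^2J$. The function $\hat v$ is integrable on this ball. For $|k|\geq1$, use $\hat v\leq\Gamma$ and $|m_Z-m|\leq|b|$. Together these give
\[
\E_{N-2}\|m_Z-m\|_+^2\leq C\Gamma J .
\]
The proposition follows from $\E_N[\ell(f)\Theta]^2\leq\Var_N\ell(f)\cdot\E_N\Theta^2$.
\end{proof}

\subsection{Proofs of the remaining theorems}\label{end}

From now on $\delta=\Gamma+N^{-1}$, as in Section 2.

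\begin{proof}[Proof of Theorem \ref{variance}]
Write $\Q=\Q(f)$ and $I=I(f)$. Apply Proposition \ref{upper} with the minimizer $\phi=v*m_f$, and Proposition \ref{lower} with $m=m_f$. By \eqref{dual} and \eqref{plus},
\[
\D_+(\phi)=\|m_f\|_+^2\leq\Q-I+C\sqrt{\Gamma I\Q} .
\]
Since $I\leq\Q$, the two propositions give
\[
\Q-C\sqrt{\delta I\Q}-(\eta-1)_+\Q\leq\Var\ell(f)\leq\Q+C\sqrt{\delta I\Q}+C\varepsilon\Q .
\]
This is \eqref{mainvar}, once $\omega_N$ is increased to be at least $N^{2/d-1}$.

The bounds on the density are in \eqref{dens}. Finally, $m=\rho_N-\nu$ has mass zero, so
\[
\int fm=\int\nu w_f\,\Big(\frac m\nu+v*m\Big).
\]
The expression in parentheses is $O(\delta)$ by \eqref{dens}, which proves \eqref{bias}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{concentration}]
Let $w=w_f$ and $\tau=\|w\|_\infty\leq\delta_0$. We have $f=w+v*(\nu w)+\alpha$. So for $t\in[0,1]$, the tilt of $\PP_N$ by $e^{t\ell(f)}$ belongs to the family \eqref{family}, with
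\[
\nu_t=(1+tw)\nu,\qquad \varphi_t=tw-\log(1+tw).
\]
Here $\int\nu_t=N$, $\nu_t=(1+O(\tau))\nu\leq2$ and $\|\varphi_t\|_\infty\leq\tau$. Apply Propositions \ref{upper} and \ref{lower} to this gas, with the same $\phi$, $\alpha$ and $m$ as in the previous proof. Its variance $\Var^{(t)}\ell(f)$ equals $\Q(f)(1+O(e(f)+\sqrt\tau))$. Now \eqref{laplace} follows from
\[
\log\E\,e^{\ell(f)-\E\ell(f)}=\int_0^1(1-t)\Var^{(t)}\ell(f)\,dt .
\]

The quantity $e(f)$ does not change when $f$ is multiplied by a constant. Chernoff's bound, with \eqref{laplace} applied to multiples of $f$, gives \eqref{tail}. Under the assumptions of the last statement, $e(f)\to0$. Then \eqref{laplace}, applied to $tf/\sqrt{\Q(f)}$, shows that the Laplace transforms converge to $e^{t^2/2}$ for every real $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
We return to the original variables. By Lemma \ref{thermal}, hypotheses 1 and 2 hold for large $N$. For fixed $t>0$, let
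\[
q_N(t)=\min_{\phi,\alpha}\Big\{t\theta\int(f-\phi-\alpha)^2\,d\mu_\beta+\int|\nabla\phi|^2\Big\},\qquad \theta=N\beta .
\]
We claim that $q_N(t)\to\sigma^2(f)$.

For the upper bound, take $\phi\in\dot H^1$ equal to $f-\alpha$ on $\Sigma$. Because the boundary is Lipschitz, $\phi$ is a limit in $\dot H^1$ of bounded functions equal to $f-\alpha$ in a neighborhood of $\Sigma$. For each of these, the first term in $q_N(t)$ tends to zero by Lemma \ref{thermal}.

For the lower bound, take $w\in C_c^\infty$ with $\int w\,d\mu_V=0$, and let $m_N=(w-\int w\,d\mu_\beta)\mu_\beta$. By Lemma \ref{thermal}, $m_N\to w\mu_V$ in $\dot H^{-1}$ and $\int fm_N\to\int fw\,d\mu_V$. Also $\theta^{-1}\int m_N^2/\mu_\beta\to0$. The duality \eqref{dual} gives
\[
\liminf q_N(t)\geq2\int fw\,d\mu_V-\|w\mu_V\|_{\dot H^{-1}}^2 .
\]
The annihilator of the measures $w\mu_V$ consists of the elements of $\dot H^1$ that are a.e.\ constant on $\Sigma$. By orthogonal projection, the supremum of the right side over $w$ is $\sigma^2(f)$. This proves the claim.

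We have $\beta\Q(f)=q_N(1)$ and $\frac12\beta I(f)\leq q_N(1)-q_N(\frac12)$. Therefore $\beta\Q(f)\to\sigma^2(f)$ and $\beta I(f)\to0$. Also $\beta\|w_f\|_\infty^2\leq\beta(\osc f)^2\to0$. If $\sigma(f)>0$, Theorem \ref{concentration} concludes the proof. If $\sigma(f)=0$, Theorem \ref{variance} does.
\end{proof}

\section{Appendix 1}

Here we prove Lemma \ref{fourier}. Let $\mathcal K$ be either $W$ or $e^{v_1}-1$, and write $-\Delta\mathcal K=\Gamma\sigma$. With $\lambda_1$ the uniform probability on the unit sphere, the two measures are
\[
\sigma=\Gamma^{-1}e^{-v}|\nabla v|^2\qquad\text{and}\qquad \sigma=e^{v(1)}\lambda_1-\Gamma^{-1}e^{v_1}|\nabla v_1|^2 .
\]
The first has no atom at the origin, since $e^{-v}$ vanishes there to infinite order.

In both cases $\sigma$ is radial and has mass one, by the divergence theorem. Its total variation is at most $C$. For $L\geq1$ we have $|\sigma|(\{|x|>L\})\leq Cv(L)\leq C/L$. It follows that
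\[
|1-\hat\sigma(k)|\leq\int\min(2,|k|^2|x|^2)\,d|\sigma|\leq C|k| .
\]
Since $\mathcal K=v*\sigma$, we obtain $|\widehat{\mathcal K}-\hat v|\leq C_1\Gamma/|k|$, where $C_1$ depends only on $d$.

Take $C_0=2C_1$. If $C_0|k|\leq\sqrt\Gamma$, then $C_1\Gamma/|k|\leq\hat v\gamma/(1+\gamma)$. Otherwise $C_1\Gamma/|k|\leq C\sqrt\Gamma$. This proves the bound for $W$, and the upper bound with $e^{v_1}-1$ in place of $\widetilde W$. The difference between these last two kernels is $e^{v_1}(e^{v_1-v}-1)$, whose $L^1$ norm is at most $C\Gamma$. \qed

\section{Appendix 2}

Here we prove Lemma \ref{thermal}. Under hypothesis a and for large $\theta$, the thermal equilibrium measure exists and solves \eqref{EL}; see \cite{AS2}. It is bounded, because $g\geq0$ and $V$ is bounded below.

Let $M=\|\mu_V\|_\infty$, $m=\mu_V-\mu_\beta$ and $H=g*m$. By \eqref{EL}, there is a constant $t$ such that
\[
\mu_\beta=Me^{-\theta\zeta+\theta(H-t)} .
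\]
On $\{H>t\}$ we have $m\leq0$: inside $\Sigma$ because $\mu_\beta>M$ there, and outside because $\mu_V=0$. Also $m\neq0$, since $\mu_\beta$ is positive everywhere. Lemma \ref{maxp} gives $H\leq t$, which is the first assertion.

Next, by Jensen's inequality,
\[
\|m\|_{\dot H^{-1}}^2=\int(H-t)\,m\leq\int(t-H)\,\mu_\beta
=\frac1\theta\int\mu_\beta\log\frac{Me^{-\theta\zeta}}{\mu_\beta}\leq\frac1\theta\log\int Me^{-\theta\zeta}.
\]
Since $\zeta\geq0$ and $\int e^{-\theta_0\zeta}<\infty$, this shows that $\|m\|_{\dot H^{-1}}\to0$. Finally, $\zeta$ is bounded below by some $\zeta_U>0$ outside $U$. Hence
\[
\theta\mu_\beta(\R^d\setminus U)\leq M\theta e^{-(\theta-\theta_0)\zeta_U}\int e^{-\theta_0\zeta}\longrightarrow0 .\qquad\qed
\]

\end{document}
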